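# On Polynomial Rates for Almost Commuting Matrices in the Rank Metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two matrices almost commute in the rank metric if their commutator has small rank. We study how large a perturbation is needed to make such matrices commute exactly.

Our main result is a polynomial bound that holds over every field. If $A,B$ are $n\times n$ matrices with $\operatorname{rank}(AB-BA)\le k$, then perturbations of rank $O(n^{46/47}k^{1/47})$ make them commute. Invertibility can be preserved, so the group $\mathbb Z^2$ is polynomially stable in the rank metric. The exponent $1/47$ cannot be raised beyond $1/2$. We also prove a polynomial bound for any fixed number of unitary or self-adjoint matrices, which strengthens a qualitative theorem of Elek and Grabowski (2021).

The proofs build on an idea that Ramya and Tengse (2022) applied to commutative ROABPs: study commuting matrices through their ideal of dependencies, its normal set, and the linear functionals on its quotient ring.

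## 1 Introduction

Halmos [Hal76] asked whether almost commuting self-adjoint matrices are close to commuting ones in the operator norm, independently of the dimension. Lin [Lin97] proved that they are. His proof gives no rate, and finding one became a problem of its own. Hastings [Has09] obtained a polynomial rate, and Kachkovskiy and Safarov [KS16] obtained the optimal one. For permutations in the Hamming metric, Arzhantseva and Păunescu [AP15] proved the qualitative statement, and Becker and Mosheiff [BM21] proved *polynomial stability*.

We consider the *rank metric*, which makes sense for arbitrary matrices over any field. The distance between two tuples of matrices is
$$\operatorname{dist}(\mathbf A,\mathbf A')=\max_i \operatorname{rank}(A_i-A_i').$$
Elek and Grabowski [EG21] showed that unitary or self-adjoint matrices whose commutators have rank $o(n)$ are within $o(n)$ of commuting matrices. They state no rate. Bauer, Blachar and Greenfeld [BBG24] record the problem without spectral restrictions as open.

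The following example shows that the distance can be much larger than the rank of the commutator.

**Example 1.1 (A missing corner).** Let $\Omega$ be the set of $(a,b)\in\{0,\dots,2t-1\}^2$ with $a<t$ or $b\ge t$. On the space with basis $\Omega$, let $A$ increase $a$ by one and let $B$ increase $b$ by one, a step out of $\Omega$ giving zero. The products $AB$ and $BA$ differ only on $(t-1,t-1)$, so $[A,B]$ has rank one. However, $B^tA^t=0$ while $A^tB^t$ has rank $t^2$.

Take $k$ copies of this pair, so that $n=3kt^2$. If a commuting pair is at distance $e$, then its $t$-th powers are within $te$ of $A^t$ and $B^t$. Hence $kt^2=\operatorname{rank}[A^t,B^t]\le 4te$, that is, $e\ge\sqrt{nk/48}$. Adding the identity to $A$ and $B$ gives an invertible example.

So the best one can hope for is a power law.

**Question 1.2.** Is there a constant $c>0$ such that matrices with commutators of rank at most $\delta n$ are within $O(\delta^c n)$ of commuting matrices?

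### 1.1 Our results

We answer Question 1.2 positively for all pairs of matrices.

**Theorem 1.3.** *There is an absolute constant $C$ such that the following holds over every field $\mathbb F$. If $A,B\in\mathbb F^{n\times n}$ and $\operatorname{rank}[A,B]\le k$, then there are commuting $A',B'\in\mathbb F^{n\times n}$ with*
$$\operatorname{rank}(A-A'),\ \operatorname{rank}(B-B')\ \le\ Cn\,(k/n)^{1/47}.$$
*If $A$ and $B$ are invertible, then $A'$ and $B'$ can be chosen invertible.*

Since $ABA^{-1}B^{-1}-I$ has the same rank as $[A,B]$, the last sentence says that $\mathbb Z^2$ is polynomially stable in the rank metric. The dimension does not need to be enlarged.

In the setting of Elek and Grabowski, we answer the question for any number of matrices.

**Theorem 1.4.** *For every $r$ there are $C_r,c_r>0$ such that the following holds. Let each of $A_1,\dots,A_r\in\mathbb C^{n\times n}$ be unitary or self-adjoint, and let $\operatorname{rank}[A_i,A_j]\le k$ for all $i,j$. Then $(A_1,\dots,A_r)$ is within $C_r\,n\,(k/n)^{c_r}$ of a simultaneously diagonalisable tuple.*

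We know of no earlier polynomial bound in either setting. We do not determine the optimal exponents: for pairs, the optimum lies between $1/47$ and $1/2$.

### 1.2 An overview of the proof

**A very high level overview.** Ramya and Tengse [RT22] identify the ring generated by commuting matrices with a polynomial ring modulo the *ideal of dependencies*. They use the normal set of this ideal as a basis. Following [MMM93, MS95], they describe the quotient ring by linear functionals, which they then replace by evaluations at points.

We apply this to *approximate* dependencies, that is, polynomials $f$ for which $f(A,B)$ has small rank. We make the set of dependencies grow in three stages, corresponding to the plane, a curve, and finitely many points.

**From the plane to a curve.** Choose a polynomial $P$ whose kernel is almost as large as that of any polynomial of somewhat higher degree. Modulo this kernel, the space is almost filled by independent squares $\operatorname{span}\{A^aB^bv: a,b<\ell\}$. Each square is cheap to correct. On the kernel, $P$ is a dependency.

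**The difficulty.** It is tempting to continue by cutting along a pair of almost invariant subspaces. But a cut at scale $L$ generally creates a commutator of rank about $n/L$, and correcting what remains multiplies this rank by a power of $L$. One can avoid this by finding a range of scales that carries little dimension, but that gives only a logarithmic rate.

**From a curve to points.** We instead remove *strips*. A strip is a copy of a quotient ring $\mathbb F[x,y]/(p,g)$, where $p$ divides $P$ and $g$ has much larger degree. It is split off using a functional on this ring. Duality forces $A$ and $B$ to enter a strip only in low degree and to leave it only in high degree, so no short word crosses it. Removing a strip therefore does not increase the rank of the commutator at all, and we may remove as many as we like.

When no strip is left, $A$ and $B$ each nearly satisfy a univariate polynomial of small degree. Such a pair is easy to correct.

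**Self-adjoint tuples.** Here there are no nilpotents, so every dependency can be replaced by the irreducible components of its variety. We repeat the first stage on each component, and diagonalise each piece by evaluating at points.

### 1.3 Landscape of earlier techniques

Covering a space by polynomial images of single vectors, and diagonalising the pieces by evaluation, is the approach of [EG21]. That work also uses the effective Nullstellensatz and Macaulay's growth bound. Both [EG21] and [BM21] build their coverings in the style of Ornstein and Weiss [OW87], using many scales. Our packing lemma uses one scale and needs no inner product. It rests on a theorem about locally linearly dependent operators [BŠ99, MŠ02].

Splitting a space by a vector and a functional with prescribed moments is familiar from the two-sided Lanczos method. Lemma 4.4 is a quantitative case of the stability of finite-dimensional algebras proved in [BBG24]. To our knowledge, the removal of strips without increasing the commutator (Lemma 4.2) is new.

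## 2 Preliminaries

**Notation.**

- $\mathbf A=(A_1,\dots,A_r)$ is a tuple of operators on an $n$-dimensional space $V$. Its *defect* is $\sum_{i<j}\operatorname{rank}[A_i,A_j]$. Bounds $k$ on the defect are taken to be at least $1$, since otherwise the matrices already commute.
- $R=\mathbb F[x_1,\dots,x_r]$, and $R_t$ is the space of polynomials of degree at most $t$. When $r=2$ we write $x,y$ and $A,B$.
- For $f\in R$, the operator $\hat f$ is obtained by substituting $A_1^{a_1}\cdots A_r^{a_r}$ for each monomial $\mathbf x^{\mathbf a}$.
- For subspaces, $U\subseteq_e U'$ means $\dim\big((U+U')/U'\big)\le e$.

We use the following elementary rules without comment.

**Fact 2.1.**

1. If $U\subseteq_eU'$ and $U'\subseteq_{e'}U''$, then $U\subseteq_{e+e'}U''$.
2. If $U\subseteq_eU'$, then $MU\subseteq_eMU'$ for every operator $M$.
3. If $U\subseteq_eU'$ and $U\subseteq_eU''$, then $U\subseteq_{2e}U'\cap U''$.
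4. If $\operatorname{rank}(M-M')\le e$, then $MU\subseteq_eM'U$ and $\ker M\subseteq_e\ker M'$.

The standard facts from commutative algebra that we need are stated in Appendix A.

## 3 Algebraic structure of almost commuting matrices

### 3.1 Reordering products

We first check that, in low degree, the order of the matrices hardly matters.

**Lemma 3.1.** *Let $\mathbf A$ have defect at most $k$, and let $t\ge1$. There are subspaces $Z_t$ of dimension at most $t^rk$ and $G_t$ of codimension at most $t^rk$ with the following property. If $w,w'$ are non-commutative polynomials of degree at most $t$ with the same image in $R$, then $w(\mathbf A)-w'(\mathbf A)$ has image in $Z_t$ and vanishes on $G_t$.*

*Proof.* Let $Z_1$ be the sum of the images of the commutators, and let $Z_t=\sum_{|\mathbf a|<t}\widehat{\mathbf x^{\mathbf a}}Z_1$. A word of length $j$ differs from its sorted version by terms $\pm w_1[A_i,A_{i'}]w_2$, where $w_1$ has length at most $j-2$. By induction on $j$, every word of length $j$ therefore maps $Z_1$ into $Z_{j+1}$.

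The difference $w(\mathbf A)-w'(\mathbf A)$ is a combination of such terms with $w_1$ of length at most $t-2$, so its image lies in $Z_t$. For $G_t$, take the annihilator of the space $Z_t$ of the transposed tuple. ∎

### 3.2 Packing with polynomial images

The next lemma is known [BŠ99, MŠ02]. We include its short proof.

**Lemma 3.2.** *Let $S$ be an $m$-dimensional space acting linearly by maps $X\to Y$, where $X,Y$ are finite-dimensional. If every $v\in X$ is killed by some nonzero $q\in S$, then some nonzero $q\in S$ acts with rank less than $m$.*

*Proof.* If $\mathbb F$ is finite, then $X$ is a union of fewer than $|\mathbb F|^m$ kernels. One of them has codimension less than $m$.

If $\mathbb F$ is infinite, choose $v$ for which $Sv$ has the largest dimension $j$, so $j<m$. Let $q_1v,\dots,q_jv$ be a basis of $Sv$, and let $q\neq0$ kill $v$. Suppose $qz\notin Sv$ for some $z$. Then the vectors $q_1(v+\tau z),\dots,q_j(v+\tau z),qz$ are independent at $\tau=0$, and hence at some $\tau\ne0$. They all lie in $S(v+\tau z)$, which contradicts maximality. So the image of $q$ lies in $Sv$. ∎

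For $S\subseteq R$ and $v\in V$, write $Sv=\{\hat fv:f\in S\}$.

**Lemma 3.3 (Packing).** *Let $\mathbf A$ have defect at most $k$. Let $\mathfrak p\subset R$ be a prime ideal, and let $S\subseteq R_s$ be a nonzero subspace with $S\cap\mathfrak p=0$, where $s\ge1$. Let $K\subseteq V$ be a subspace, and let $K_0\subseteq K$ have codimension at most $e$ in $K$, with $Sv\subseteq K$ for all $v\in K_0$.*

*Then for every $\ell\ge1$ there are $P\in R_{\ell s}\setminus\mathfrak p$ and $v_1,\dots,v_J\in K_0$ such that each $Sv_i$ has dimension $\dim S$, the sum*
$$(K\cap\ker\hat P)\oplus Sv_1\oplus\dots\oplus Sv_J$$
*is direct, and its codimension in $K$ is at most $n/\ell+e+\dim S+(\ell s)^rk$.*

*Proof.* Let $\nu(t)$ be the maximum of $\dim(K\cap\ker\hat f)$ over $f\in R_t\setminus\mathfrak p$. This function is nondecreasing and lies between $0$ and $n$. So there is $0\le i<\ell$ with $\nu((i+1)s)\le\nu(is)+n/\ell$. Let $P$ attain $\nu(is)$, and put $K'=K\cap\ker\hat P$.

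Take a maximal family $v_1,\dots,v_J\in K_0$ for which $(f_1,\dots,f_J)\mapsto\sum\hat f_jv_j$ is an injective map $S^J\to K/K'$. Put $W=\sum Sv_j$. By maximality, every $v\in K_0$ has a nonzero $q\in S$ with $\hat qv\in K'+W$. Lemma 3.2 gives a single nonzero $q\in S$ with $\hat qK\subseteq_{e+\dim S}K'+W$. As $\hat P$ kills $K'$,
$$\dim \hat P\hat qK\le\dim W+e+\dim S.$$
On the other hand, $Pq\notin\mathfrak p$ and $\deg Pq\le(i+1)s$. Hence
$$\dim\widehat{Pq}\,K\ge\dim K-\dim K'-n/\ell.$$
By Lemma 3.1, the two left-hand sides differ by at most $(\ell s)^rk$. ∎

### 3.3 Quotient rings along a curve

Let $r=2$. The following rings are the models for our strips.

**Lemma 3.4.** *Let $p\in R$ have degree $d\ge1$, let $L\ge2d$, and let $u\in\{1,xy\}$ be coprime to $p$. There are a quotient ring $N$ of $R/(p)$ and a functional $\lambda$ on $N$ with the following properties, where $N_t$ is the image of $R_t$.*

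1. *$\dim N=dL$ and $N=N_{d+L-2}$.*
2. *A polynomial of degree less than $L$ that vanishes in $N$ is a multiple of $p$.*
3. *The form $(m,m')\mapsto\lambda(mm')$ is nondegenerate, and $N_{L-2}^\perp=N_{d-1}$.*
4. *$u$ is a unit of $N$.*

*Proof.* Write the top-degree form of $p$ as $y^ap_0$ with $y\nmid p_0$. The form $g_L=x^{L-\deg p_0}p_0+y^L$ is coprime to it. The ring $R/(p,u)$ has dimension at most $2d$, so it is spanned by polynomials of degree less than $2d\le L$. We can therefore add terms of lower degree to $g_L$ to get a polynomial $g\equiv1\pmod{(p,u)}$.

Put $N=R/(p,g)$. Item 4 holds because $(p,g,u)=R$. Items 1 and 2 follow from Fact A.1.

Let $s=d+L-2$, and let $\lambda$ be a nonzero functional vanishing on $N_{s-1}$. By Fact A.1, each $m\in N_t\setminus N_{t-1}$ has some $m'\in N_{s-t}$ with $\lambda(mm')\ne0$. So the form is nondegenerate. If $t\ge d$, this $m'$ lies in $N_{L-2}$, which shows $N_{L-2}^\perp\subseteq N_{d-1}$. The reverse inclusion holds because $N_{d-1}N_{L-2}\subseteq N_{s-1}$. ∎

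## 4 Proof of the main theorem

We prove both assertions of Theorem 1.3 together. Put $u=1$ for the first and $u=xy$ for the second, and call a pair *admissible* if $\hat u$ is invertible.

Let $\Delta(A,B)$ be the distance from $(A,B)$ to the nearest commuting admissible pair. It is subadditive under direct sums, and changing the pair by distance $e$ changes it by at most $e$. Fix an integer $\ell\ge2$, and set
$$D=2\ell^2,\qquad L=D\ell .$$
All implied constants in this section are absolute.

### 4.1 Reducing to a curve

**Lemma 4.1.** *Let $(A,B)$ be admissible, with defect at most $k$. There are a nonzero $P\in R_D$ and an admissible pair $(A_1,B_1)$ of size at most $n$ such that $[A_1,B_1]$ and $P(A_1,B_1)$ have rank $O(D^4k)$, and*
$$\Delta(A,B)\le\Delta(A_1,B_1)+O(n/\ell+D^2k).$$

*Proof.* Apply Lemma 3.3 with $\mathfrak p=0$, $S=\operatorname{span}\{x^ay^b:a,b<\ell\}$, $s=2\ell$, $K=V$ and $K_0=G_D$. We obtain $V=\ker\hat P\oplus W\oplus W'$. Here $\dim W'=O(n/\ell+D^2k)$, and $W$ has the basis $A^aB^bv_i$ with $a,b<\ell$ and $i\le J$.

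Since $v_i\in G_D$, the operators $A$ and $B$ act on this basis by increasing $a$ and $b$. Replace them on $W$ by the cyclic shifts of $a$ and $b$ modulo $\ell$. These commute and are invertible. Each differs from the original operator on at most $J\ell\le n/\ell$ basis vectors. On $W'$, use the identity for both.

Let $Y$ be the space of $v\in\ker\hat P$ with $Av,Bv\in\ker\hat P$. It is cut out of $\ker\hat P$ by $[\hat P,A]$ and $[\hat P,B]$, so its codimension there is at most $e=2(D+1)^2k$. Extend $A|_Y$ and $B|_Y$ to operators $A_1,B_1$ on $\ker\hat P$, choosing the extensions invertible if $A,B$ are. This proves the bound on $\Delta$.

If $v,A_1v,B_1v\in Y$, then $[A_1,B_1]v=[A,B]v$. So $\operatorname{rank}[A_1,B_1]\le k+3e$. If $A_1^aB_1^bv\in Y$ for all $a+b<D$, then $P(A_1,B_1)v=\hat Pv=0$. So $\operatorname{rank}P(A_1,B_1)\le D^2e$. ∎

### 4.2 Removing strips

Let $p\in R$ have degree $d$, with $1\le d\le D$. We say that $v$ *generates a strip along $p$* if $v\in G_{4L}\cap\ker\hat p$ and, for every $f\in R_{4L}$,
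$$\hat fv\in Z_{4L}+\operatorname{im}\hat p\quad\Longrightarrow\quad p\mid f .$$

**Lemma 4.2.** *Let $(A,B)$ be admissible, let $p$ be coprime to $u$, and let $v$ generate a strip along $p$. Then there is an admissible pair $(A',B')$ of size $n-dL$ such that*

1. *$\Delta(A,B)\le\Delta(A',B')+2d^2$;*
2. *$\operatorname{rank}w(A',B')\le\operatorname{rank}w(A,B)$ for every non-commutative polynomial $w$ of degree at most $D$.*

*Proof.* Take $N$ and $\lambda$ from Lemma 3.4. Choose a linear lift $m\mapsto f_m$ from $N$ to $R$ that maps each $N_t$ into $R_t$.

The functional $f\mapsto\lambda(u^{-1}f)$ vanishes on multiples of $p$. Since $v$ generates a strip, there is a functional $\varphi$ on $V$ that vanishes on $Z_{4L}+\operatorname{im}\hat p$ and satisfies
$$\varphi(\hat fv)=\lambda(u^{-1}f)\qquad\text{for all }f\in R_{4L}.\tag{1}$$
By Lemma 3.1, for a non-commutative polynomial $w$ of degree at most $4L$, both $w(A,B)v$ and $\varphi\circ w(A,B)$ depend only on the image of $w$ in $R/(p)$. Every product to which we apply this has degree at most $2(d+L-2)+3\le4L$.

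**The splitting.** Define $\iota:N\to V$ and $\Phi:V\to N$ by
$$\iota(m)=\hat f_m\hat u\,v,\qquad\lambda\big(m\,\Phi(z)\big)=\varphi(\hat f_mz)\quad\text{for all }m\in N.$$
By (1), the maps $\Phi\iota$, $\Phi A\iota$ and $\Phi B\iota$ are multiplication by $1$, $x$ and $y$ on $N$. So $V=\iota(N)\oplus V'$, where $V'=\ker\Phi$. The diagonal blocks of $A,B$ on $\iota(N)$ commute, and they form an admissible pair because $u$ is a unit. Let $A',B'$ be the diagonal blocks on $V'$.

**The off-diagonal blocks.** Let $m\in N_{L-2}$. The polynomial $xf_m-f_{xm}$ has degree less than $L$ and vanishes in $N$, so it is a multiple of $p$. This has two consequences. First,
$$A\,\iota(m)=\iota(xm)\qquad\text{for }m\in N_{L-2}.\tag{2}$$
Second, for $z\in V'$ we have $\lambda(m\,\Phi(Az))=\varphi(\hat f_mAz)=\varphi(\hat f_{xm}z)=0$. Hence
$$\Phi(AV')\subseteq N_{L-2}^\perp=N_{d-1}.\tag{3}$$
The same statements hold for $B$ and $y$. As $\dim N/N_{L-2}=\dim N_{d-1}\le d^2$, each off-diagonal block has rank at most $d^2$. Deleting these blocks proves item 1.

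**Short words do not cross the strip.** We claim that for every word $w$ of length $j\le L-d$ and every $z\in V'$,
$$w(A,B)z-w(A',B')z\in\iota(N_{d-2+j}).$$
This is clear for $j=0$. For the inductive step, let $z'\in V'$ and $m\in N_{d-2+j}\subseteq N_{L-2}$. By (2),
$$A(z'+\iota(m))=A'z'+\iota\big(\Phi(Az')+xm\big),$$
and by (3) the argument of $\iota$ lies in $N_{d-1+j}$. The same holds for $B$, which proves the claim.

Since $D\le L-d$, the operator $w(A',B')$ is a diagonal block of $w(A,B)$ whenever $\deg w\le D$. This proves item 2.

**Admissibility.** Suppose that $u=xy$, that $z\in V'$, and that $A'z=0$. Then $Az=\iota(m)=A\,\widehat{yf_m}\,v$ for some $m$, so $z=\widehat{yf_m}\,v$. By (1), $\Phi(z)=x^{-1}m$. But $\Phi(z)=0$, so $m=0$ and $z=0$. Thus $A'$ is invertible, and so is $B'$ by the same argument. ∎

### 4.3 Pairs without strips

**Lemma 4.3.** *Let $(A,B)$ be admissible and let $0\ne P\in R_D$. Suppose that $[A,B]$ and $\hat P$ have rank at most $k_1$, where $k_1\ge1$. Suppose also that there is no strip along any nonconstant divisor of $P$ that is coprime to $u$.*

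*Then there are nonzero $\rho\in\mathbb F[x]$ and $\sigma\in\mathbb F[y]$ of degree $O(D^3L)$ such that $\rho(A)$ and $\sigma(B)$ have rank $O(D^7L^2k_1)$.*

*Proof.* We construct $\rho$. The construction of $\sigma$ is the same, with the other variable eliminated.

Put $\kappa=D^2L^2k_1$, and write $U\preceq U'$ for $U\subseteq_{O(\kappa)}U'$. By Lemma 3.1, reordering a polynomial of degree $O(DL)$ changes its value by rank $O(\kappa)$.

**One irreducible factor.** Let $\pi$ be an irreducible factor of $P$, with multiplicity $c$. We claim that there is a nonzero $\rho_\pi\in\mathbb F[x]$ of degree $O(D^2L)$ with
$$\dim\big(\rho_\pi(A)\ker\hat\pi\big)=O(D\kappa).\tag{4}$$
If $\pi$ divides $u$, then $\ker\hat\pi=0$ and we take $\rho_\pi=1$. Otherwise, define
$$H_j=\ker\hat\pi\cap\operatorname{im}\widehat{\pi^{j-1}},$$
so that $H_1=\ker\hat\pi$.

Fix $1\le j\le c$, and let $p=\pi^j$. Let $S$ be a complement to the multiples of $p$ in $R_{4L}$. It acts by maps
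$$G_{4L}\cap\ker\hat p\ \longrightarrow\ V/(Z_{4L}+\operatorname{im}\hat p).$$
No vector generates a strip along $p$, so Lemma 3.2 applies. It gives $q\in R_{4L}$ with $p\nmid q$ and
$$\hat q\ker\hat p\preceq\operatorname{im}\hat p .$$

Write $q=\pi^iq_1$ with $\pi\nmid q_1$, so that $i\le j-1$. Apply Fact A.2 to $q_1$ and $p$, and multiply the identity by $\pi^{j-1}$. We get
$$\rho_j\,\pi^{j-1}=\alpha q+\beta p,$$
where $0\ne\rho_j\in\mathbb F[x]$ and all degrees are $O(DL)$.

Now $H_j=\widehat{\pi^{j-1}}\ker\big(\hat\pi\,\widehat{\pi^{j-1}}\big)\preceq\widehat{\pi^{j-1}}\ker\hat p$. Therefore
$$\rho_j(A)H_j\ \preceq\ \hat\alpha\hat q\ker\hat p\ \preceq\ \hat\alpha\operatorname{im}\hat p\ \preceq\ \operatorname{im}\hat p .$$
Also $\rho_j(A)H_j\preceq\ker\hat\pi$, because $[\hat\pi,\rho_j(A)]$ has rank $O(\kappa)$. Together these give
$$\rho_j(A)H_j\preceq H_{j+1}.$$

Finally, write $P=\pi^cP_1$. Fact A.2 gives a nonzero $\rho_{c+1}=\alpha'\pi+\beta'P_1$ in $\mathbb F[x]$, again with degrees $O(DL)$. Then
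$$\rho_{c+1}(A)H_{c+1}\ \preceq\ \widehat{\beta'}\,\widehat{P_1}\operatorname{im}\widehat{\pi^c}\ \preceq\ \widehat{\beta'}\operatorname{im}\hat P\ \preceq\ 0 .$$
The errors add over these $c+1\le D+1$ steps. So $\rho_\pi=\rho_1\cdots\rho_{c+1}$ satisfies (4).

**All factors.** After scaling, $P=\pi_1\cdots\pi_h$ with irreducible $\pi_i$ and $h\le D$. For $0\le i\le h$, put
$$M_i=(\rho_{\pi_1}\cdots\rho_{\pi_i})(A)\;\widehat{\pi_{i+1}\cdots\pi_h}.$$
Then $M_0=\hat P$, and $M_h=\rho(A)$ for $\rho=\rho_{\pi_1}\cdots\rho_{\pi_h}$, which has degree $O(D^3L)$.

For $i\ge1$, let $M$ be $M_i$ with the factor $\rho_{\pi_i}(A)$ omitted. By Lemma 3.1, $\hat\pi_iM-M_{i-1}$ has rank $O(D^6L^2k_1)$. So $\operatorname{im}M\subseteq_e\ker\hat\pi_i$ with $e=\operatorname{rank}M_{i-1}+O(D^6L^2k_1)$. Applying $\rho_{\pi_i}(A)$ and using (4), we get
$$\operatorname{rank}M_i\le\operatorname{rank}M_{i-1}+O(D^6L^2k_1).$$
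Summing over $i$ finishes the proof. ∎

**Lemma 4.4.** *Let $(A,B)$ be admissible, and let $\rho,\sigma$ be nonzero univariate polynomials of degree at most $t$. If $[A,B]$, $\rho(A)$ and $\sigma(B)$ have rank at most $e$, then $\Delta(A,B)\le3(t+1)^2e$.*

*Proof.* Let $U$ be the sum of the three images, and let $Z=\sum_{a,b\ge0}A^aB^bU$. Division by $\sigma$ and then by $\rho$ shows that the terms with $a,b\le t$ already span $Z$. So $\dim Z\le3(t+1)^2e$.

The space $Z$ is invariant under $A$. It is invariant under $B$ because $BA^a-A^aB$ has image in $\sum_iA^iU$. The pair induced on $V/Z$ commutes and is admissible. Transfer it to a complement of $Z$, and use the identity on $Z$. The new operators differ from $A$ and $B$ by maps with image in $Z$. ∎

### 4.4 The proof

**Theorem 1.3 (restated).** *If $(A,B)$ is admissible and $\operatorname{rank}[A,B]\le k$, then $\Delta(A,B)=O(n^{46/47}k^{1/47})$.*

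*Proof.* We may assume $1\le k\le n$.

**Moving to a curve.** At a cost of $O(n/\ell+D^2k)$, Lemma 4.1 gives a nonzero $P\in R_D$ and an admissible pair on which the commutator and $P$ have rank at most $k_1=O(D^4k)$.

**Removing all strips.** As long as there is a strip along a nonconstant divisor of $P$ coprime to $u$, remove it using Lemma 4.2. The ranks of the commutator and of $P$ stay at most $k_1$. Each step removes $dL$ dimensions and costs $2d^2\le(2/\ell)\,dL$. So the process ends, and its total cost is at most $2n/\ell$.

**Correcting what is left.** By Lemmas 4.3 and 4.4, the remaining pair can be corrected at a cost of
$$O\big((D^3L)^2\cdot D^7L^2k_1\big)=O(D^{17}L^4k)=O(\ell^{46}k).$$

**Adding the costs.** We have shown $\Delta(A,B)=O(n/\ell+\ell^{46}k)$. Take $\ell=\lceil(n/k)^{1/47}\rceil+1$. ∎

## 5 Unitary and self-adjoint tuples

In this section $\mathbb F=\mathbb C$, and implied constants depend on $r$. Until the final proof, $\mathbf A$ is a self-adjoint tuple of defect at most $k$.

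For $\mathcal G\subseteq R$, let $\mathbf V(\mathcal G)$ be its zero set and let $K(\mathcal G)=\bigcap_{g\in\mathcal G}\ker\hat g$. For $X\subseteq\mathbb C^r$, let $I_t(X)$ be the space of polynomials in $R_t$ that vanish on $X$.

### 5.1 Splitting along components

This is the only step that uses self-adjointness.

**Lemma 5.1.** *Let $t\ge3$ and $\mathcal G\subseteq R_t$. If $\mathbf V(\mathcal G)\subseteq X_1\cup\dots\cup X_m$ with $0\le m\le t$, then*
$$K(\mathcal G)\subseteq_e\sum_iK(I_t(X_i)),\qquad\text{where } e=t^{O(1)}k.$$

*Proof.* Put $H_i=\sum_f\hat f^{\,*}\hat f$, where $f$ runs over a basis of $I_t(X_i)$. Then $H_i$ is self-adjoint, with kernel $K(I_t(X_i))$. It is a non-commutative polynomial in $\mathbf A$ whose image $h_i\in R_{2t}$ vanishes on $X_i$.

By Fact A.4, some power $(h_1\cdots h_m)^b$ is a combination of elements of $\mathcal G$, with $b\ge1$ and all degrees at most $t^{O(1)}$. By Lemma 3.1,
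$$K(\mathcal G)\subseteq_{t^{O(1)}k}\ker(H_1^b\cdots H_m^b).$$

Next, suppose that $H$ is self-adjoint and $\operatorname{rank}[H,M]\le e'$. We show that
$$\ker(HM)\subseteq_{2e'}\ker H+\ker M .\tag{5}$$
With respect to $V=\ker H\oplus\operatorname{im}H$, the off-diagonal blocks $M_{01}$ and $M_{10}$ of $M$ have rank at most $e'$. If $(z_0,z_1)\in\ker(HM)$, then $M_{10}z_0+M_{11}z_1=0$. On the subspace where $M_{10}z_0=0$ and $M_{01}z_1=0$, this gives $z_1\in\ker M$. That proves (5).

Apply (5) with $H=H_i^b$ and $M=H_{i+1}^b\cdots H_m^b$ for $i=1,\dots,m$. Each commutator has rank $t^{O(1)}k$ by Lemma 3.1, and $\ker H_i^b=\ker H_i$. ∎

### 5.2 Eigenvectors from evaluations

For a subspace $U$, call $z$ an *eigenvector modulo $U$* if there is $\mathbf a\in\mathbb C^r$ with $(A_i-a_i)z\in U$ for all $i$. Let $E(U)$ be the span of all such vectors.

We say that $K$ is *covered at cost $e$* if $K\subseteq_eE(U)$ for some $U$ of dimension at most $e$. Costs add when we take sums of subspaces.

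**Lemma 5.2.** *For each $-1\le j\le r$ there is a constant $C$, depending only on $r$ and $j$, with the following property. If $D,\ell\ge2$, $\mathcal G\subseteq R_D$ and $\dim\mathbf V(\mathcal G)\le j$, then $K(\mathcal G)$ is covered at cost $Cn/\ell+(D\ell)^Ck$.*

*Proof.* We use induction on $j$. For $j=-1$ the zero set is empty, and Lemma 5.1 with $m=0$ applies.

For $j\ge0$, put $s=D^r\ell$ and $t=s^2$. By Fact A.3, $\mathbf V(\mathcal G)$ has at most $D^r$ irreducible components, and each component $X$ is the zero set of $I_t(X)$. By Lemma 5.1, it suffices to cover each space $K=K(I_t(X))$ at cost $O(n/s)+s^{O(1)}k$.

**Packing.** Let $K_0=K(I_{t+s}(X))\cap G_{t+s}$. It has codimension $s^{O(1)}k$ in $K$, by Lemmas 5.1 and 3.1. For $v\in K_0$, $f\in R_s$ and $g\in I_t(X)$, we have $\hat g\hat fv=\widehat{gf}\,v=0$. So $\hat fv\in K$.

Apply Lemma 3.3 to the ideal of $X$, with $S$ a complement of $I_s(X)$ in $R_s$ and with $s$ in place of $\ell$. Up to codimension $n/s+s^{O(1)}k$, the space $K$ equals
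$$K\big(I_t(X)\cup\{P\}\big)\oplus Sv_1\oplus\dots\oplus Sv_J,$$
where $P\in R_t$ does not vanish identically on $X$. The zero set of $I_t(X)\cup\{P\}$ has dimension less than $j$. So the first summand is covered at the required cost by induction, with $(t,s)$ in place of $(D,\ell)$.

**Evaluating.** Let $\mu_i=\dim R_i/I_i(X)$. Choose $\mu_s$ points of $X$ on which evaluation is a bijection from $S$. Let $f_{\mathbf a}\in S$ be the Lagrange basis, indexed by these points.

Each $(x_i-a_i)f_{\mathbf a}$ lies in the space $T$ of elements of $R_{s+1}/I_{s+1}(X)$ that vanish at all the chosen points. We have $\dim T=\mu_{s+1}-\mu_s$, which is at most $r\mu_s/s$ by Fact A.5.

For $v\in K_0$, the space $Tv$ is well defined, and each $\hat f_{\mathbf a}v$ is an eigenvector modulo $Tv$. Therefore $\sum_iSv_i\subseteq E\big(\sum_iTv_i\big)$. Finally, $\dim\sum_iTv_i\le rJ\mu_s/s\le rn/s$. ∎

*Proof of Theorem 1.4.* If $A_i$ is unitary, then $[A_i^*,M]=-A_i^*[A_i,M]A_i^*$ for every $M$. So all commutators among the $A_i$ and their adjoints have rank at most $k$. The real and imaginary parts of the $A_i$ thus form a self-adjoint $2r$-tuple of defect $O(k)$. It suffices to correct this tuple.

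Apply Lemma 5.2 to it, with $\mathcal G=\emptyset$ and $D=2$. The whole space $V$ is covered at cost $e=O(n/\ell+\ell^Ck)$, say by $E(U)$. Choose a basis of $E(U)$ consisting of eigenvectors modulo $U$, and extend it to a basis of $V$.

Define operators that are diagonal in this basis. Use the associated points $\mathbf a$ as eigenvalues on the basis of $E(U)$, and use $0$ on the added vectors. Each new operator differs from the old one by rank at most $\dim U+\operatorname{codim}E(U)\le2e$. Take $\ell=\lceil(n/k)^{1/(C+1)}\rceil+1$. ∎

## 6 Open questions

The main question left open is the optimal exponent. Is every pair with $\operatorname{rank}[A,B]\le k$ within $O(\sqrt{nk})$ of a commuting pair, matching Example 1.1? Our exponent can be improved by more careful counting. However, our argument discards a subspace of dimension about $k\ell^2$ in order to work at scale $\ell$, so reaching $1/2$ appears to need a further idea.

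In Theorem 1.4, the exponent $c_r$ decays quickly with $r$. We do not know whether it can be taken independent of $r$.

## A Standard facts from commutative algebra

**Fact A.1 (Complete intersections; see [Eis95, Chapters 17 and 21]).** *Let $p,g\in\mathbb F[x,y]$ have degrees $d,L\ge1$ and coprime top-degree forms $\bar p,\bar g$. Every $f\in(p,g)$ can be written as $\alpha p+\beta g$ with $\deg\alpha p,\deg\beta g\le\deg f$. Consequently, the associated graded ring of $\mathbb F[x,y]/(p,g)$ for the degree filtration is $\mathbb F[x,y]/(\bar p,\bar g)$.*

*This graded ring has dimension $dL$ and top degree $s=d+L-2$. Its part of degree $s$ is one-dimensional, and multiplication is a perfect pairing between degrees $t$ and $s-t$.*

**Fact A.2 (Elimination).** *Let $f,g\in\mathbb F[x,y]$ be nonzero and coprime, of degrees at most $d_1,d_2\ge1$. Then some nonzero $\rho\in\mathbb F[x]$ equals $\alpha f+\beta g$, where $\rho,\alpha,\beta$ have degree $O(d_1d_2)$.*

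*Proof.* If $f$ or $g$ lies in $\mathbb F[x]$, take that polynomial. Otherwise take the resultant with respect to $y$, and read off $\alpha,\beta$ from the adjugate of the Sylvester matrix. ∎

**Fact A.3 ([Hei83]).** *The zero set in $\mathbb C^r$ of polynomials of degree at most $D$ has at most $D^r$ irreducible components. Each component is the zero set of polynomials of degree at most $D^r$.*

**Fact A.4 (Effective Nullstellensatz [Kol88]).** *Let $t\ge3$, and let $f,g_1,\dots,g_m\in\mathbb C[x_1,\dots,x_r]$ have degree at most $t$. If $f$ vanishes on the common zeros of the $g_i$, then $f^b=\sum q_ig_i$, where $b\ge1$ and all the $\deg q_i$ are at most $t^{O_r(1)}$.*

**Fact A.5 (Growth of normal sets; compare [EG21]).** *For $X\subseteq\mathbb C^r$, the numbers $\mu_t=\dim R_t/I_t(X)$ satisfy $(t+1)\mu_{t+1}\le(t+r+1)\mu_t$.*

*Proof.* Take the normal set of the ideal of $X$ for a degree-compatible monomial order, and multiply its members by all powers of a new variable $x_0$. The resulting set of monomials is closed under division, and has $\mu_t$ members of degree $t$.

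Let each member $\mathbf x^{\mathbf a}$ of degree $t+1$ send weight $a_i$ to $\mathbf x^{\mathbf a}/x_i$, for each $i$ with $a_i>0$. It sends $t+1$ in total. A member $\mathbf x^{\mathbf b}$ of degree $t$ receives at most $\sum_{i=0}^r(b_i+1)=t+r+1$. ∎
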